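\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bs}{\bar\sigma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title{Rigidity of the first conformal Steklov eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
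\maketitle

\begin{abstract}
We prove that on a compact surface with boundary other than the disc, orientable or not, every conformal class contains a metric whose length-normalised first Steklov eigenvalue exceeds $2\pi$. This settles the rigidity conjecture stated by Matthiesen and Petrides and shows that every conformal class contains a smooth maximising metric. More generally, any finite number of nonzero normalised eigenvalues of any metric on the disc can be exceeded simultaneously in any such class. The gain comes from a bubble corrected by Green's functions. In the orientable case its size is given by the holomorphic one-forms on the double of the surface.
\end{abstract}

\section{Introduction}

Eigenvalue optimisation is one of the main ways of producing canonical metrics, harmonic maps and minimal surfaces. Throughout, a \emph{surface} is smooth, compact and connected, has non-empty boundary, and need not be orientable. The Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\dots$ of a Riemannian surface $(\Sigma,g)$ are the numbers $\sigma$ for which
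$$\Delta u=0\ \text{ in }\Sigma,\qquad \de_\nu u=\sigma u\ \text{ on }\de\Sigma$$
has a nonzero solution. For a conformal class $c$ we write
$$\bs_k(g)=\sigma_k(g)\,|\de\Sigma|_g,\qquad \sigma_k^*(\Sigma,c)=\sup_{g\in c}\bs_k(g).$$
Weinstock \cite{W} proved that $\sigma_1^*=2\pi$ on the disc. Fraser and Schoen \cite{FS11,FS13,FS16} showed that maximisers among all metrics come from free boundary minimal surfaces in Euclidean balls, and that maximisers in a conformal class come from free boundary harmonic maps. The subject is surveyed in \cite{CGGS}.

Conformal invariance allows a maximising sequence to concentrate all its length at one boundary point. The limit is a disc, so $\sigma_1^*(\Sigma,c)\ge2\pi$ always. Petrides \cite{P19} proved that this is the only obstruction to existence: a smooth maximiser exists whenever
\begin{equation}\label{eq:gap}
\sigma_1^*(\Sigma,c)>2\pi .
\end{equation}
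Does \eqref{eq:gap} hold in every conformal class on every surface other than the disc?

That it does is the conjecture stated by Matthiesen and Petrides in \cite{MP}. They treat annuli and M\"obius bands, using uniqueness theorems from \cite{FS16} that are special to those surfaces together with a gluing construction (on the status of which see \cite{P24}). Karpukhin and Stern \cite{KS} obtain \eqref{eq:gap} for certain conformal classes with many boundary components. The analogue for the Laplacian on closed surfaces was proved by Petrides in \cite{P14}. In this article we prove the conjecture in full, by showing that a concentrating disc can always gain from the rest of the surface. The gain is measured by the following quantity. We write $\HH$ for the open upper half-plane.

\begin{definition}\label{def:J}
Let $(\Sigma,c)$ be a surface with a conformal class and let $a\in\de\Sigma$. Choose a conformal coordinate $\zeta$ identifying a punctured neighbourhood of $a$ with $\{\zeta\in\overline\HH:|\zeta|\ge1\}$, so that $-1/\zeta$ is a boundary chart centred at $a$. Let $\xi,\eta$ be the harmonic functions on $\Sigma\setminus\{a\}$ with $\de_\nu\xi=0$ and $\eta=0$ on $\de\Sigma\setminus\{a\}$, and
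\begin{equation}\label{eq:xieta}
\xi=\Re\Big(\zeta+\frac\alpha\zeta\Big)+O(|\zeta|^{-2}),\qquad
\eta=\Im\Big(\zeta+\frac\beta\zeta\Big)+O(|\zeta|^{-2})
\end{equation}
for some $\alpha,\beta\in\R$. We call $f=\xi+i\eta$ the \emph{dipole map} and set
$$\J(a):=\pi(\beta-\alpha).$$
\end{definition}

\begin{remark}
Up to constants, $\xi$ and $\eta$ are derivatives at $a$ of the Neumann and Dirichlet Green's functions. We show in Appendix \ref{app:J} that $\J(a)>0$ unless $\Sigma$ is a disc. When $\Sigma$ is orientable, $\J(a)=2\pi^2\sum_j|\phi_j(a)|^2$, where $\{\phi_j\}$ is an orthonormal basis of holomorphic one-forms on the double of $\Sigma$ and norms at $a$ are taken in the chart $-1/\zeta$.
\end{remark}

Our approach comes from Sharp's study of $\alpha$-harmonic maps \cite{S}, which builds on work of Malchiodi--Rupflin--Sharp \cite{MRS} and Rupflin \cite{R}. There a bubble on a closed surface is continued by derivatives of the Green's function rather than cut off. The energy of this adapted bubble exceeds that of the sphere by a term quadratic in the scale, whose coefficient is a multiple of $\sum_j|\phi_j(a)|^2$. Non-degeneracy in the transverse directions shows that no other effect competes with this term.

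We carry that scheme over to the Steklov problem. Roughly, we attach a copy of $\Sigma$ of size $\eps$ at a boundary point $p$ of a model surface $(M,g)$, and use $\eps f$ to collapse the resulting surface $M_\eps$ back onto $M$ by a map $F$. If $M$ is a disc then $M_\eps$ is conformal to $\Sigma$ for every $\eps$, and $F$ is an adapted bubble. There is a boundary measure on $M_\eps$ for which $u\circ F$ satisfies the Steklov boundary condition exactly, for every eigenfunction $u$ of $M$. For weakly conformal $\Phi:M\to\R^n$ we find (Proposition \ref{prop:energy})
$$\int_{M_\eps}|\D(\Phi\circ F)|^2=\int_M|\D\Phi|^2+\tfrac12|\D\Phi(p)|^2\,\J(a)\,\eps^2+O(\eps^3).$$

This says only that an \emph{average} of eigenvalues increases, whereas a multiple eigenvalue may split at the same order $\eps^2$. We remove the splitting by a second perturbation of size $\eps^2$, found by a separation argument of the kind used for extremal metrics by Nadirashvili \cite{N} and by Fraser and Schoen \cite{FS16}. The outcome is our main result.

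\begin{theorem}\label{thm:main}
Let $\Sigma$ be a surface which is not a disc and let $c$ be any conformal class on $\Sigma$. Then
$$\sigma_1^*(\Sigma,c)>2\pi.$$
Consequently, on every surface, every conformal class contains a smooth metric which maximises $\bs_1$ in that class.
\end{theorem}

The argument uses neither the symmetry of the round disc nor any property special to the first eigenvalue. Writing $M\natural\Sigma$ for the boundary connected sum, we in fact prove the following.

\begin{theorem}\label{thm:glue}
Let $(M,g)$ be any Riemannian surface, let $(\Sigma,c)$ be a surface which is not a disc, and let $m\ge1$. Then $M\natural\Sigma$ carries a smooth metric $\tilde g$ with
$$\bs_k(\tilde g)>\bs_k(g)\qquad\text{for all }1\le k\le m.$$
If $M$ is a disc, so that $M\natural\Sigma\cong\Sigma$, then $\tilde g$ can be chosen in $c$.

More precisely, given $a\in\de\Sigma$ and $\theta\in(0,1)$, the construction of Section \ref{sec:models} yields such metrics $g_\eps$ along a sequence $\eps\to0$, with
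\begin{equation}\label{eq:gain}
\bs_k(g_\eps)>\bs_k(g)+\theta\,\sigma_1(g)\,\sigma_k(g)\,\J(a)\,\eps^2\qquad\text{for all }1\le k\le m.
\end{equation}
\end{theorem}

Rigidity for the whole conformal spectrum follows.

\begin{corollary}\label{cor:k}
If $\Sigma$ is not a disc then $\sigma_k^*(\Sigma,c)>2\pi k$ for every conformal class $c$ and every $k\ge1$.
\end{corollary}

\begin{remark}
Medvedev \cite{Me} proved that $\inf_c\sigma_k^*(\Sigma,c)=2\pi k$ on every surface. By Corollary \ref{cor:k} this infimum is attained only on the disc. Likewise, the inequality $\bs_1\le 2V_{rc}$ of \cite{FS11} shows that the relative conformal area $V_{rc}$ exceeds $\pi$ on every surface other than the disc.
\end{remark}

\begin{remark}
Strict inequalities under surgery for the supremum over \emph{all} conformal classes have been obtained by Karpukhin--Kusner--McGrath--Stern \cite{KKMS}, by Petrides \cite{P24} and, for closed surfaces, by Karpukhin--Petrides--Stern \cite{KPS}. As in the last two papers, our argument finally rests on the fact that an eigenmap has nonzero derivative at the point of surgery. Those works choose the attached piece to suit their estimates, whereas Theorem \ref{thm:main} requires its conformal type to be arbitrary. We do not address the attachment of a strip between distinct boundary components, which \cite{KPS} identifies as the remaining obstacle to maximising $\bs_1$ over all metrics.
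\end{remark}

\paragraph{Outline of the paper}
Section \ref{sec:prelim} constructs $M_\eps$, the collapsing map and the boundary measure, and proves non-degeneracy in the transverse directions. Section \ref{sec:proof} deduces the main results from the expansions of Section \ref{sec:exp} and the error estimate of Section \ref{sec:est}. The dipole map is constructed in Appendix \ref{app:f}, and the sign of $\J$ is determined in Appendix \ref{app:J}. Beyond standard elliptic theory, the only result we import is Theorem \ref{thm:pet}, which is needed only for the existence statement in Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We write $E(v)=\int|\D v|^2$ for the Dirichlet integral, which is conformally invariant. The Steklov spectrum depends only on the conformal class and on the length measure $\mu$ of the boundary. Every smooth positive measure on the boundary is the length measure of some smooth metric in the class, so we shall specify metrics by giving the pair $(E,\mu)$. A subspace of $H^1$ of codimension at most $k$ meets the span of the first $k+1$ eigenfunctions non-trivially. Hence
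\begin{equation}\label{eq:minmax}
E(v)>s\int v^2\dd\mu\ \text{ for all $v\neq0$ in a subspace of codimension $\le k$}\quad\Longrightarrow\quad\sigma_k>s.
\end{equation}

\subsection{The adapted surfaces}\label{sec:models}

Fix $(\Sigma,c)$, $a$, $\zeta$ and $f$ as in Definition \ref{def:J}. For $T\ge1$ let $\Sigma_T$ be the compact set obtained by removing $a$ and $\{|\zeta|>T\}$ from $\Sigma$. Let $D_s=\{z\in\overline\HH:|z|\le s\}$, and let $R$ be the constant from Lemma \ref{lem:f}.

Let $(M,g)$ be a Riemannian surface with boundary measure $\mu$ and boundary length $L$. Fix $p\in\de M$ and a conformal boundary chart $z=x+iy$ centred at $p$, whose image contains $D_{3r}$ for some $r>0$, scaled so that
$$\mathrm{d}\mu=\rho(x)\dd x,\qquad\rho(0)=1.$$
If $M$ is a disc we take $z$ to be a conformal diffeomorphism from $M$ minus a boundary point onto $\overline\HH$.

For $2\eps R<r$ let $M_\eps$ be obtained by gluing $M\setminus\{|z|<\eps R\}$ to $U_\eps:=\Sigma_{2r/\eps}$, through the identification $z=\eps\zeta$ on the \emph{neck}
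$$A_\eps=\{z\in\overline\HH:\eps R\le|z|\le2r\}.$$
Thus $U_\eps$ is the union of the neck and the \emph{core} $K=\Sigma_R$. The surface $M_\eps\cong M\natural\Sigma$ inherits a smooth conformal structure.

\begin{remark}\label{rmk:disc}
If $M$ is a disc then $\zeta=z/\eps$ identifies the whole of $M\setminus\{|z|<\eps R\}$ with $\{|\zeta|\ge R\}\cup\{a\}$. In this case $M_\eps$ is conformally equivalent to $(\Sigma,c)$ for every $\eps$.
\end{remark}

\begin{remark}[Notation]
Fix a metric $g_\Sigma\in c$ on $\Sigma\setminus\{a\}$ equal to $|\mathrm{d}\zeta|^2$ for $|\zeta|\ge R$, and a metric $g_M$ conformal to $g$ and equal to $|\mathrm{d}z|^2$ on $D_{2r}$. Then $\eps^2g_\Sigma$ and $g_M$ patch together to a reference metric on $M_\eps$, in which $K$ has area $O(\eps^2)$. Unless stated otherwise, gradients, Laplacians and norms on $M$ and $M_\eps$ refer to these reference metrics, and
$$\|w\|^2=\int_{M_\eps}|\D w|^2+w^2 .$$
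We always take $\eps$ small. Constants $C$ and $O(\cdot)$ may depend on all fixed data, but never on $\eps$ or on the test functions in an inequality.
\end{remark}

Let $\phi:\C\to[0,1]$ be smooth and radial, equal to $1$ for $|z|\le r$ and to $0$ for $|z|\ge3r/2$. The \emph{collapsing map} $F=F_\eps:M_\eps\to M$ is the identity outside $U_\eps$, and is given on $U_\eps$, in the chart $z$, by
\begin{equation}\label{eq:F}
F=F_1+iF_2=\begin{cases}\eps f&\text{on }\Sigma_{r/\eps},\\ z+\phi(z)\big(\eps f(z/\eps)-z\big)&\text{on }A_\eps.\end{cases}
\end{equation}
It is smooth, and Lemma \ref{lem:f} gives
\begin{equation}\label{eq:Fest}
|\D^j(F-z)|\le C\eps^2|z|^{-1-j}\ \text{ on }A_\eps\ \ (j=0,1,2),\qquad |F|\le C\eps,\ \ |\D F|\le C\ \text{ on }K.
\end{equation}
The same lemma shows that $F_2\ge0$, so $F(U_\eps)\subset D_{2r}$. Since $\phi$ is radial, it also shows that
\begin{equation}\label{eq:Fbdy}
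F_2=0,\qquad\de_\nu F_1=0,\qquad\de_\nu F_2<0\qquad\text{on }\de M_\eps\cap U_\eps .
\end{equation}
In particular $F(\de M_\eps)\subset\de M$.

We define a smooth positive measure on $\de M_\eps$ by
\begin{equation}\label{eq:mu}
\mathrm{d}\mu_\eps=-\rho(F_1)\,\de_\nu F_2\dd s\ \text{ on }\de M_\eps\cap U_\eps,\qquad\mu_\eps=\mu\ \text{ elsewhere}.
\end{equation}
By \eqref{eq:F} and \eqref{eq:Fest},
\begin{equation}\label{eq:muest}
\mathrm{d}\mu_\eps=\big(\rho(x)+O(\eps^2x^{-2})\big)\dd x\ \text{ for }\eps R\le|x|\le2r,\qquad \mathrm{d}\mu_\eps\le C\eps\dd s_{g_\Sigma}\ \text{ on }\de M_\eps\cap K.
\end{equation}
If $u$ is a Steklov eigenfunction of $(M,g)$ we call $u\circ F$ an \emph{adapted eigenfunction}.

Finally we allow a perturbation away from $p$. Let $\mathcal H$ be the vector space of pairs $h=(S,\varphi)$, where $S$ is a smooth, symmetric, trace-free endomorphism field on $M$, $\varphi\in C^\infty(\de M)$, and both vanish near $p$. \emph{If $M$ is a disc we require $S=0$.} For fixed $h$ and small $\eps$ these data are defined on $M_\eps$, and we put
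\begin{equation}\label{eq:pert}
E_{\eps,h}(v)=\int_{M_\eps}\langle e^{\eps^2S}\D v,\D v\rangle,\qquad\mu_{\eps,h}=\mu_\eps+\eps^2\varphi\,\mu,\qquad L_{\eps,h}=\mu_{\eps,h}(\de M_\eps).
\end{equation}
As $\det e^{\eps^2S}=1$, these are the Dirichlet integral, boundary measure and boundary length of a smooth metric $g_{\eps,h}$ on $M_\eps$. If $M$ is a disc then $g_{\eps,h}\in c$ by Remark \ref{rmk:disc}.

\subsection{Background results and non-degeneracy}

Existence of maximisers will follow from the next theorem, which we quote in the form given in \cite{MP}.

\begin{theorem}[Petrides {\cite[Theorem 2]{P19}}]\label{thm:pet}
If $\sigma_1^*(\Sigma,c)>2\pi$ then there is a smooth metric $g\in c$ with $\bs_1(g)=\sigma_1^*(\Sigma,c)$.
\end{theorem}

We compare functions on $M_\eps$ with functions on $M$ as follows.

\begin{lemma}\label{lem:ext}
There is a linear map $H^1(M_\eps)\to H^1(M)$, $w\mapsto\hat w$, such that $\hat w=w$ on $M\setminus D_{\eps R}$ and
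$$\|\hat w\|_{H^1(M)}+\|w\|_{L^4(M_\eps)}\le C\|w\|,\qquad\Big|\int w^2\dd\mu_\eps-\int\hat w^2\dd\mu\Big|\le C\eps^{1/2}\|w\|^2 .$$
In particular $\int w^2\dd\mu_\eps\le C\|w\|^2$.
\end{lemma}

\begin{proof}
Work in the coordinate $\zeta=z/\eps$. Let $b$ be the mean of $w$ over the half-annulus $A=\{R\le|\zeta|\le2R\}$, fix a bounded extension operator $\mathcal E:H^1(A)\to H^1(D_{2R})$, and put $\hat w=b+\mathcal E(w-b)$ for $|\zeta|\le R$. The Poincar\'e inequality on the fixed connected domains $A$ and $\Sigma_{2R}$, together with conformal invariance of $E$, gives
\begin{equation}\label{eq:poinc}
\|w-b\|_{H^1(\Sigma_{2R},g_\Sigma)}+\|\hat w-b\|_{H^1(D_{2R},|\mathrm{d}\zeta|^2)}\le CE(w)^{1/2}.
\end{equation}
Hence $E(\hat w)\le CE(w)$. Since $\hat w=w$ on the fixed open set $M\setminus D_{2r}$, the Poincar\'e inequality on $M$ gives $\|\hat w\|_{H^1(M)}\le C\|w\|$.

The set $A$ has area comparable to $\eps^2$ in $M$, so
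$$|b|\le C\eps^{-1/4}\|\hat w\|_{L^8(M)}\le C\eps^{-1/4}\|w\|.$$
Applying the Sobolev and trace inequalities to \eqref{eq:poinc} and using \eqref{eq:muest}, we obtain
\begin{gather*}
\int_Kw^4\le C\eps^2\big(b^4+E(w)^2\big)\le C\|w\|^4,\\
\int_{\de M_\eps\cap K}w^2\dd\mu_\eps+\int_{-\eps R}^{\eps R}\hat w^2\dd\mu\le C\eps\big(b^2+E(w)\big)\le C\eps^{1/2}\|w\|^2 .
\end{gather*}
Outside $K$ we have $w=\hat w$, and the $L^4$ bound follows. By \eqref{eq:muest}, the remaining difference of the boundary integrals is at most
$$C\,\|\eps^2x^{-2}\|_{L^2(|x|\ge\eps R)}\,\|\hat w\|^2_{L^4(\de M)}\le C\eps^{1/2}\|w\|^2 .\qedhere$$
\end{proof}

For a Steklov eigenvalue $s>0$ of $(M,g)$ define
$$q_s(v,w)=\int_{M_\eps}\D v\cdot\D w-s\int vw\dd\mu_\eps .$$
Let $N_s$ be the space of $w\in H^1(M_\eps)$ such that $\hat w$ is orthogonal in $L^2(\mu)$ to all eigenfunctions of $(M,g)$ with eigenvalue at most $s$, constants included.

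\begin{lemma}\label{lem:nondeg}
There is $c_0>0$ such that $q_s(w,w)\ge c_0\|w\|^2$ for all small $\eps$ and all $w\in N_s$.
\end{lemma}

\begin{proof}
Otherwise there are $\eps\to0$ and $w_\eps\in N_s$ with $\|w_\eps\|=1$ and $\limsup q_s(w_\eps,w_\eps)\le0$. Along a subsequence $\hat w_\eps\to w$ weakly in $H^1(M)$, and strongly in $L^2(M)$ and $L^2(\mu)$. Lower semicontinuity on $M\setminus D_\delta$, followed by $\delta\to0$, gives $E(w)\le\liminf E(w_\eps)$. Let $s^+$ be the least eigenvalue of $(M,g)$ above $s$. The orthogonality conditions pass to $w$, so by Lemma \ref{lem:ext}
$$s^+\int w^2\dd\mu\le E(w)\le\limsup E(w_\eps)\le s\int w^2\dd\mu .$$
Hence $w=0$ and $E(w_\eps)\to0$. Moreover $\int_{M_\eps}w_\eps^2\le\int_M\hat w_\eps^2+|K|^{1/2}\|w_\eps\|_{L^4}^2\to0$. This contradicts $\|w_\eps\|=1$.
\end{proof}

\section{Proofs of the main results, given the expansions and estimates}\label{sec:proof}

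\begin{proof}[Proof of Theorem \ref{thm:glue}]
Let $s_1<\dots<s_l$ be the distinct numbers among $\sigma_1(g),\dots,\sigma_m(g)$. Let $V_1,\dots,V_l$ be the corresponding full eigenspaces, normed by $|u|=\|u\|_{L^2(\mu)}$. Put $\kappa=\theta s_1\J(a)$, which is positive by Lemma \ref{lem:J}. For $h\in\mathcal H$ consider the quadratic forms
$$Q_j^{\eps,h}(v)=E_{\eps,h}(v)-s_j\,\frac{L+\kappa\eps^2}{L_{\eps,h}}\int v^2\dd\mu_{\eps,h},\qquad v\in H^1(M_\eps).$$
By Proposition \ref{prop:mass}, $L_{\eps,h}=L+O(\eps^2)$. Together with Lemma \ref{lem:ext} this shows that, for fixed $h$, the associated bilinear forms satisfy
\begin{equation}\label{eq:Qq}
|Q_j^{\eps,h}(v,w)-q_{s_j}(v,w)|\le C\eps^2\|v\|\|w\| .
\end{equation}

We first study $Q_j^{\eps,h}$ on adapted eigenfunctions. For $u\in V_j$ set
$$B_j^\eps(u)=\eps^{-2}Q_j^{\eps,0}(u\circ F).$$
Since $E(u)=s_j\int u^2\dd\mu$, Propositions \ref{prop:mass} and \ref{prop:energy} show that $B_j^\eps(u)$ stays bounded as $\eps\to0$. The spaces $V_j$ are finite-dimensional, so we may fix a sequence $\eps\to0$ along which each $B_j^\eps$ converges to a quadratic form $B_j$ on $V_j$. From now on $\eps$ belongs to this sequence.

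Fix $h=(S,\varphi)$. Then $L_{\eps,h}=L_{\eps,0}+\eps^2\int\varphi\dd\mu$, and on the support of $h$ the map $F$ tends to the identity in $C^1$. Therefore, uniformly for $u$ in the unit sphere of $V_j$,
\begin{equation}\label{eq:lim}
\eps^{-2}Q_j^{\eps,h}(u\circ F)\longrightarrow B_j(u)+H_j^h(u),
\end{equation}
where
$$H_j^h(u)=\int_M\langle S\D u,\D u\rangle-s_j\int\varphi\Big(u^2-\frac1L\int u^2\dd\mu\Big)\dd\mu .$$
Note that $H_j^h$ is linear in $h$.

\paragraph{Claim:} There is $h\in\mathcal H$ such that $B_j+H_j^h$ is positive definite on $V_j$ for every $j$.

\medskip
Assume the Claim for now and fix such an $h$. Let $u\in V_j$ and $w\in N_{s_j}$. We have $\|u\circ F\|\le C|u|$ by \eqref{eq:Fest}. Hence \eqref{eq:Qq}, \eqref{eq:lim} and Lemmata \ref{lem:nondeg} and \ref{lem:res} give $c_1>0$ such that, for small $\eps$,
$$Q_j^{\eps,h}(u\circ F+w)\ge c_1\eps^2|u|^2-C\eps^{3/2}|u|\|w\|+c_1\|w\|^2\ge\frac{c_1}2\big(\eps^2|u|^2+\|w\|^2\big).$$
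So the map $(u,w)\mapsto u\circ F+w$ is injective, and $Q_j^{\eps,h}$ is positive definite on its image.

Let $k_j$ be the least index with $\sigma_{k_j}(g)=s_j$. The space $N_{s_j}$ is defined by $k_j+\dim V_j$ linear conditions, so this image has codimension at most $k_j$. By \eqref{eq:minmax}, every $k$ with $\sigma_k(g)=s_j$ satisfies
$$\bs_k(g_{\eps,h})\ge\bs_{k_j}(g_{\eps,h})>s_j(L+\kappa\eps^2).$$
This is \eqref{eq:gain} with $g_\eps=g_{\eps,h}$, and $g_\eps\in c$ when $M$ is a disc.

\medskip
We now prove the \textbf{Claim}. Let $\mathcal Q$ be the finite-dimensional space of tuples $P=(P_1,\dots,P_l)$, where $P_j$ is a quadratic form on $V_j$. The tuples of positive definite forms make up an open convex cone $\mathcal Q_+$. If the Claim fails, this cone misses the affine subspace $\{B+H^h:h\in\mathcal H\}$. There is then a nonzero linear functional $\ell$ on $\mathcal Q$ with
\begin{equation}\label{eq:sep}
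\ell\ge0\ \text{ on }\mathcal Q_+,\qquad\ell(H^h)=0\ \text{ for all }h\in\mathcal H,\qquad\ell(B)\le0 .
\end{equation}
By the first property, $\ell$ is represented on each factor by a positive semi-definite matrix. Diagonalising these matrices, we find $n\ge1$ and nonzero $u_i\in V_{j(i)}$ such that
$$\ell(P)=\sum_{i=1}^nP_{j(i)}(u_i).$$
Put $\lambda_i=s_{j(i)}$ and $\Phi=(u_1,\dots,u_n)$.

Taking $h=(0,\varphi)$ in \eqref{eq:sep} shows that $\sum\lambda_iu_i^2$ equals its mean value on $\de M\setminus\{p\}$, and hence on $\de M$. This mean is positive, so after rescaling $\ell$ we have
\begin{equation}\label{eq:ellipsoid}
\sum_i\lambda_iu_i^2=1\ \text{ on }\de M,\qquad\text{and therefore}\qquad E(\Phi)=L .
\end{equation}

Next, $\Phi$ is weakly conformal. If $M$ is not a disc, taking $h=(S,0)$ shows that the trace-free part of $\sum\mathrm{d}u_i\otimes\mathrm{d}u_i$ vanishes on $M\setminus\{p\}$, hence on $M$. If $M$ is a disc, differentiating \eqref{eq:ellipsoid} along the boundary shows that the normal and tangential derivatives of $\Phi$ are orthogonal there. Identify $M$ conformally with $\{|\tau|\le1\}\subset\C$. The holomorphic function $\tau^2\,\de_\tau\Phi\cdot\de_\tau\Phi$ is then real on the unit circle and zero at the origin, so it vanishes identically.

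By conformality, the boundary condition and $\rho(0)=1$,
\begin{equation}\label{eq:dPhi}
\tfrac12|\D\Phi(p)|^2=|\de_y\Phi(p)|^2=\sum_i\lambda_i^2u_i(p)^2\ge s_1 .
\end{equation}
Since $F$ maps $\de M_\eps$ into $\de M$, we also have $\sum\lambda_i(u_i\circ F)^2=1$ on $\de M_\eps$. It follows that
$$\eps^2\ell(B^\eps)=E(\Phi\circ F)-(L+\kappa\eps^2).$$
Proposition \ref{prop:energy}, \eqref{eq:ellipsoid} and \eqref{eq:dPhi} now give
$$\ell(B)=\tfrac12|\D\Phi(p)|^2\J(a)-\kappa\ge(1-\theta)s_1\J(a)>0 .$$
This contradicts \eqref{eq:sep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:glue} with $m=1$ and $(M,g)$ the Euclidean unit disc, for which $\bs_1=2\pi$. This gives $\sigma_1^*(\Sigma,c)>2\pi$, and Theorem \ref{thm:pet} provides a smooth maximiser. On the disc itself the Euclidean metric is a maximiser by \cite{W}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:k}]
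We attach $k-1$ discs in the standard way (compare \cite{CE,P19}). By Theorem \ref{thm:main} and scaling, there is a smooth positive measure $\mu$ on $\de\Sigma$ with $\sigma_1(c,\mu)=1$ and total mass $L>2\pi$. Choose $k-1$ disjoint boundary charts with image $D_1$. In the $i$th chart put
$$\mathrm{d}\mu^i_\delta=\chi(x)\frac{2\delta}{\delta^2+x^2}\dd x,$$
where $\chi\in C_c^\infty((-1,1),[0,1])$ equals $1$ near $0$. The mass of $\mu_\delta=\mu+\sum_i\mu_\delta^i$ tends to $L+2\pi(k-1)>2\pi k$ as $\delta\to0$. It therefore suffices to show that $\liminf\sigma_k(c,\mu_\delta)\ge1$.

In the span of the first $k+1$ eigenfunctions of $(c,\mu_\delta)$ choose $v_\delta$ with $E(v_\delta)=1$ and with zero integral against $\mu$ and each $\mu_\delta^i$. Then $\sigma_k(c,\mu_\delta)^{-1}\le\int v_\delta^2\dd\mu_\delta$. Any sequence $\delta\to0$ has a subsequence along which $v_\delta\rightharpoonup v^0$ in $H^1(\Sigma)$, with $\int v^0\dd\mu=0$.

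In the $i$th chart, extend $v_\delta$ to $\overline\HH$ by inversion in $|z|=1$ and transfer it to the unit disc by $z\mapsto(z-\sqrt{-1}\,\delta)/(z+\sqrt{-1}\,\delta)$. The measure $\mu_\delta^i$ becomes arclength times a weight in $[0,1]$ tending to $1$ almost everywhere. The transferred functions have energy at most $2$ and zero weighted mean. So a subsequence converges weakly in $H^1$ to some $v^i$ with zero mean on the circle.

The regions of $\Sigma$ seen by these $k$ limits are asymptotically disjoint, so $\sum_{i\ge0}E(v^i)\le1$. The traces converge strongly in $L^2$, and the first eigenvalue equals $1$ on each limiting surface. Hence $\lim\int v_\delta^2\dd\mu_\delta\le\sum_{i\ge0}E(v^i)\le1$, as required.
\end{proof}

\section{Expansions along the adapted eigenfunctions}\label{sec:exp}

The core carries boundary length of order $\eps$. Our first expansion shows that the choice \eqref{eq:mu} nevertheless changes boundary integrals only at order $\eps^2$.

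\begin{proposition}\label{prop:mass}
For every $\psi\in C^\infty(\de M)$,
$$\int_{\de M_\eps}\psi\circ F\dd\mu_\eps=\int_{\de M}\psi\dd\mu+O(\eps^2).$$
\end{proposition}

\begin{proof}
Put $\Psi=\rho\psi$ and $\mathrm{d}\omega=-\de_\nu F_2\dd s$. We must show that
$$\int_{\de M_\eps\cap U_\eps}\Psi(F_1)\dd\omega=\int_{-2r}^{2r}\Psi\dd x+O(\eps^2).$$
Both sides are linear in $\Psi$, so it suffices to treat $\Psi=1$, $\Psi=x$, and $\Psi$ with $\Psi(0)=\Psi'(0)=0$. On the neck, \eqref{eq:Fest} gives $F_1=x+O(\eps^2|x|^{-1})$ and $\mathrm{d}\omega=(1+O(\eps^2x^{-2}))\dd x$.

In the last case $\Psi=O(x^2)$ and $\Psi'=O(|x|)$. The two integrands then differ by $O(\eps^2)$ on the neck, while the core and the interval $[-\eps R,\eps R]$ contribute $O(\eps^3)$.

In the first two cases, the set $r\le|x|\le2r$ contributes an error $O(\eps^2)$. On the remainder $\Sigma_T$, where $T=r/\eps$, we have $F=\eps f$. By \eqref{eq:flux},
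$$\int_{\de\Sigma\cap\Sigma_T}\mathrm{d}\omega=\eps\big(2T+O(T^{-1})\big)=2r+O(\eps^2),\qquad\int_{\de\Sigma\cap\Sigma_T}F_1\dd\omega=O(\eps^2).$$
Up to $O(\eps^2)$ these are the integrals of $1$ and $x$ over $[-r,r]$.
\end{proof}

\begin{proposition}\label{prop:energy}
For every $u\in C^\infty(M)$ we have $E(u\circ F)=E(u)+O(\eps^2)$. If $\Phi\in C^\infty(M,\R^n)$ is weakly conformal, then
$$E(\Phi\circ F)=E(\Phi)+\tfrac12|\D\Phi(p)|^2\,\J(a)\,\eps^2+O(\eps^3).$$
\end{proposition}

\begin{proof}
For a smooth field $G$ of symmetric $2\times2$ matrices on $D_{2r}$, put
$$I(G)=\int_{U_\eps}\sum_{i,j}G_{ij}(F)\,\D F_i\cdot\D F_j-\int_{D_{2r}}\operatorname{tr}G .$$
Then $E(u\circ F)-E(u)=I(G)$ with $G_{ij}=\de_iu\,\de_ju$. Similarly $E(\Phi\circ F)-E(\Phi)=I(e\,\mathrm{Id})$ with $e=\frac12|\D\Phi|^2$.

\paragraph{The general case:}
Since $I$ is linear, we may assume either that $G(0)=0$ or that $G$ is constant. If $G(0)=0$, then by \eqref{eq:Fest} the two integrands differ by $O(\eps^2|z|^{-1})$ on $A_\eps$, while $K$ and $D_{\eps R}$ contribute $O(\eps^3)$. So $I(G)=O(\eps^2)$.

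If $G$ is constant, the region $r\le|z|\le2r$ contributes $O(\eps^2)$. With $T=r/\eps$, the rest is
$$\eps^2\sum_{i,j}G_{ij}\Big(\int_{\Sigma_T}\D f_i\cdot\D f_j-\frac\pi2T^2\delta_{ij}\Big),\qquad(f_1,f_2)=(\xi,\eta),$$
which is $O(\eps^2)$ by \eqref{eq:dirichlet}.

\paragraph{The conformal case:}
Let $\tilde f$ be the diffeomorphism from Lemma \ref{lem:f} and put $\tilde F=z+\phi(z)(\eps\tilde f(z/\eps)-z)$ on $\C$. Its differential is within $\frac12+O(\eps^2)$ of the identity. It commutes with conjugation and is the identity for $|z|\ge3r/2$. So $\tilde F$ restricts to an orientation-preserving diffeomorphism of $D_{2r}$. It agrees with $F$ on $A_\eps$ and maps $D_{\eps R}$ onto $\eps\Omega_R$, where $\Omega_T=\tilde f(D_T)$. Changing variables by $\tilde F$ in $\int_{D_{2r}}e$ gives
\begin{equation}\label{eq:Ie}
I(e\,\mathrm{Id})=\int_{A_\eps}e(F)\big(|\D F|^2-2\Jac F\big)+\int_Ke(F)|\D F|^2-2\int_{\eps\Omega_R}e .
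\end{equation}
On $A_\eps$ we have
$$|\D F|^2-2\Jac F=4|\de_{\bar z}F|^2=O(\eps^4|z|^{-4}),\qquad e(F)=e(0)+O(|z|).$$
Replacing $e$ by $e(0)$ therefore changes each term of \eqref{eq:Ie} by $O(\eps^3)$, and the region $|z|\ge r$ contributes $O(\eps^4)$. The integral of $\Jac F$ over $\eps R\le|z|\le r$ is $\eps^2(|\Omega_T|-|\Omega_R|)$, again with $T=r/\eps$. We are left with
$$I(e\,\mathrm{Id})=e(0)\,\eps^2\Big(\int_{\Sigma_T}|\D f|^2-2|\Omega_T|\Big)+O(\eps^3).$$
By \eqref{eq:defect} the bracket equals $\J(a)+O(\eps)$.
\end{proof}

\section{An error estimate for the adapted eigenfunctions}\label{sec:est}

It remains to bound the interaction between adapted eigenfunctions and the transverse directions. The proof of Theorem \ref{thm:glue} needs this interaction to be $o(\eps)$.

\begin{lemma}\label{lem:res}
Let $s>0$ be a Steklov eigenvalue of $(M,g)$. For every corresponding eigenfunction $u$ and every $w\in H^1(M_\eps)$,
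$$|q_s(u\circ F,w)|\le C\eps^{3/2}\,\|u\|_{L^2(\mu)}\|w\| .$$
\end{lemma}

\begin{proof}
Normalise $\|u\|_{L^2(\mu)}=1$, so that $\|u\|_{C^2(M)}\le C$. In the chart $z$ the boundary condition reads $-\de_yu=s\rho u$ on $y=0$. By \eqref{eq:Fbdy} and \eqref{eq:mu}, on $\de M_\eps\cap U_\eps$ we have
$$\de_\nu(u\circ F)\dd s=(\de_yu)(F)\,\de_\nu F_2\dd s=s\,(u\circ F)\dd\mu_\eps .$$
The same identity holds on the rest of $\de M_\eps$, where $F$ is the identity. Integration by parts therefore leaves no boundary term:
$$q_s(u\circ F,w)=-\int_{U_\eps}\Delta(u\circ F)\,w .$$
Since $u$ is harmonic,
$$\Delta(u\circ F)=\sum_i(\de_iu)(F)\,\Delta F_i+\sum_{i,j}(\de_i\de_ju)(F)\,\big(\D F_i\cdot\D F_j-\delta_{ij}\big).$$
Here $\Delta F$ vanishes on $\Sigma_{r/\eps}$ and is $O(\eps^2)$ for $r\le|z|\le2r$. By \eqref{eq:Fest}, $\Delta(u\circ F)$ is thus $O(\eps^2|z|^{-2})$ on $A_\eps$ and $O(1)$ on $K$. Hence
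$$\int_{U_\eps}|\Delta(u\circ F)|^{4/3}\le C\eps^2+C\eps^{8/3}\int_{\eps R}^{2r}t^{-5/3}\dd t\le C\eps^2 .$$
H\"older's inequality and the $L^4$ bound of Lemma \ref{lem:ext} complete the proof.
\end{proof}

\appendix

\section{Expansions of the dipole map}\label{app:f}

\begin{lemma}\label{lem:f}
The functions $\xi,\eta$ of Definition \ref{def:J} exist, are unique, and have the following properties.
\begin{enumerate}
\item The expansions \eqref{eq:xieta} may be differentiated. In particular $|\D^j(f-\zeta)|\le C_j|\zeta|^{-1-j}$ for $|\zeta|\ge1$.
\item $\eta>0$ in the interior of $\Sigma$, and $\de_\nu\eta<0$ on $\de\Sigma\setminus\{a\}$.
\item There are $R\ge2$ and a diffeomorphism $\tilde f$ of $\C$ which commutes with conjugation, preserves $\HH$, satisfies $|D\tilde f-\mathrm{Id}|\le\frac12$, and equals $f$ on $\{\zeta\in\overline\HH:|\zeta|\ge R\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
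Let $\chi$ be a smooth radial function which vanishes on a neighbourhood of $\{|\zeta|\le1\}$ and equals $1$ for $|\zeta|\ge2$. Extended by zero, $\chi\Re\zeta$ satisfies the Neumann condition and $\chi\Im\zeta$ the Dirichlet condition. Their Laplacians are smooth and vanish near $a$. The first has integral zero, being odd in $\Re\zeta$. Solving the Neumann and Dirichlet problems on $\Sigma$, we find smooth corrections, vanishing at $a$, which make both functions harmonic.

By Schwarz reflection, near $a$ these corrections are respectively the real and the imaginary part of a power series in $1/\zeta$ with real coefficients. This gives \eqref{eq:xieta} and the first property. The difference of two solutions extends smoothly across $a$ and vanishes there, which gives uniqueness.

Near $a$ we have $\eta=(1+O(|\zeta|^{-2}))\Im\zeta\ge0$. The maximum principle and the Hopf lemma now give the second property.

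For the third, extend $f$ to $\{|\zeta|\ge1\}\subset\C$ by $f(\bar\zeta)=\overline{f(\zeta)}$, and put $\tilde f=\zeta+\chi(2\zeta/R)(f-\zeta)$. Then $|D\tilde f-\mathrm{Id}|\le CR^{-2}\le\frac12$ for large $R$, so $\tilde f$ is a diffeomorphism of $\C$. It commutes with conjugation and is asymptotic to the identity, so it preserves $\HH$.
\end{proof}

Recall that $\Omega_T=\tilde f(D_T)$.

\begin{lemma}\label{lem:int}
As $T\to\infty$,
\begin{gather}
-\int_{\de\Sigma\cap\Sigma_T}\de_\nu\eta=2T+O(T^{-1}),\qquad\int_{\de\Sigma\cap\Sigma_T}\xi\,\de_\nu\eta=O(1),\label{eq:flux}\\
\int_{\Sigma_T}|\D\xi|^2,\ \int_{\Sigma_T}|\D\eta|^2=\frac\pi2T^2+O(T^{-1}),\qquad\int_{\Sigma_T}\D\xi\cdot\D\eta=O(1),\label{eq:dirichlet}\\
\int_{\Sigma_T}|\D f|^2-2|\Omega_T|=\J(a)+O(T^{-1}).\label{eq:defect}
\end{gather}
\end{lemma}

\begin{proof}
Write $\zeta=Te^{i\vartheta}$ and let a prime denote the radial derivative. By \eqref{eq:xieta},
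\begin{align*}
\xi&=(T+\alpha T^{-1})\cos\vartheta+O(T^{-2}),&\xi'&=(1-\alpha T^{-2})\cos\vartheta+O(T^{-3}),\\
\eta&=(T-\beta T^{-1})\sin\vartheta+O(T^{-2}),&\eta'&=(1+\beta T^{-2})\sin\vartheta+O(T^{-3}).
\end{align*}
Apply Green's identities on $\Sigma_T$, using $\eta=\de_\nu\xi=0$ on $\de\Sigma$. The five quantities in \eqref{eq:flux} and \eqref{eq:dirichlet} become, in order, the integrals against $T\dd\vartheta$ over $[0,\pi]$ of
$$\eta',\qquad\eta\xi'-\xi\eta',\qquad\xi\xi',\qquad\eta\eta',\qquad\eta\xi' .$$
Substituting the expansions gives \eqref{eq:flux} and \eqref{eq:dirichlet}. For $T\ge R$, the region $\Omega_T$ is bounded by a real segment and the arc $\vartheta\mapsto f(Te^{i\vartheta})$, so
$$|\Omega_T|=\int_0^\pi\xi\,\de_\vartheta\eta\dd\vartheta=\frac\pi2\big(T^2+\alpha-\beta\big)+O(T^{-1}).$$
Together with \eqref{eq:dirichlet} this gives \eqref{eq:defect}.
\end{proof}

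\section{The sign of $\J$}\label{app:J}

The difference $\beta-\alpha$ is a boundary analogue of Schiffer's span of a plane domain \cite{Sch}, and its positivity is a version of the classical area argument. We arrange the proof so that no orientation is needed.

\begin{lemma}\label{lem:J}
If $\Sigma$ is not a disc then $\J(a)>0$ for every $a\in\de\Sigma$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:f}, $f$ is a proper map from the interior of $\Sigma$ to $\HH$. Every point of $\HH$ outside the bounded set $f(\Sigma_R)\cup\Omega_R$ is a regular value with exactly one preimage. So $f$ has degree one modulo two, and is surjective onto $\HH$.

For $T\ge R$, the set $\{|\zeta|>T\}$ is mapped outside $\Omega_T$, since $f=\tilde f$ there. Hence $f(\Sigma_T)\supset\Omega_T\cap\HH$, and the area formula gives $\int_{\Sigma_T}|\Jac f|\ge|\Omega_T|$. By \eqref{eq:defect},
$$\J(a)\ge\int_{\Sigma\setminus\{a\}}\big(|\D f|^2-2|\Jac f|\big),$$
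where the integrand is non-negative.

Suppose $\J(a)\le0$. Then $f$ is weakly conformal. It is also harmonic, and non-constant on every open set. So in each connected conformal chart it is either holomorphic or antiholomorphic, and not both. The charts in which it is holomorphic orient $\Sigma$, and $f$ becomes a proper holomorphic map of degree one from the interior of $\Sigma$ onto $\HH$. Such a map is biholomorphic, so $\Sigma$ is a disc.
\end{proof}

The last lemma is not used above. It identifies $\J$, up to a negative constant factor, with the function of the same name in \cite{S}, evaluated on the double.

\begin{lemma}
Suppose $\Sigma$ is oriented so that $\zeta$ is holomorphic, and let $\hat\Sigma$ be its double. Let $\{\phi_j\}$ be a basis of holomorphic one-forms on $\hat\Sigma$, orthonormal for $\langle\phi,\psi\rangle=\frac i2\int_{\hat\Sigma}\phi\wedge\bar\psi$. Write $\phi_j=\varphi_j\dd\tau$ in the chart $\tau=-1/\zeta$. Then
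$$\J(a)=2\pi^2\sum_j|\varphi_j(0)|^2 .$$
\end{lemma}

\begin{proof}
Extend $\xi$ evenly and $\eta$ oddly to $\hat\Sigma\setminus\{a\}$. The form $\gamma=\de\bar f=\de\xi-i\,\de\eta$ is holomorphic there. By \eqref{eq:xieta} its poles cancel, and $\gamma=(\frac12(\beta-\alpha)+O(\tau))\dd\tau$ near $a$. Since $f=-1/\tau+O(\tau)$, Stokes' theorem gives
$$\langle\phi_j,\gamma\rangle=\frac i2\int_{\hat\Sigma}\phi_j\wedge\mathrm{d}f=\frac i2\lim_{\delta\to0}\oint_{|\tau|=\delta}f\phi_j=\pi\varphi_j(0).$$
Thus $\gamma=\pi\sum_j\overline{\varphi_j(0)}\,\phi_j$. Evaluating at $\tau=0$ gives $\beta-\alpha=2\pi\sum_j|\varphi_j(0)|^2$.
\end{proof}

\end{document}
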